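# A linear twist theorem and finiteness properties of automorphism groups of Coxeter groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fioravanti recently proved Mühlherr's Twist Conjecture: angle-compatible Coxeter generating sets $S,S'$ of a group $W$ differ by finitely many elementary twists and a conjugation. We strengthen this in two ways. First, the number of twists can be bounded linearly in the $S$-length of the elements of $S'$, and this order of growth is optimal. Second, the graph of twists is the 1-skeleton of a contractible complex on which a finite-index subgroup of $\mathrm{Out}(W)$ acts freely and cocompactly. We also prove, without using the Twist Conjecture, that $\mathrm{Aut}(W)$ and $\mathrm{Out}(W)$ are of type VF, and so finitely presented, for every Coxeter group $W$ of finite rank.

## 1. Introduction

All Coxeter systems $(W,S)$ have finite rank. Two distinct generators are *adjacent* if their product has finite order. Paths and connected components in $S$ refer to this graph. For $Y\subseteq S$ put $W_Y=\langle Y\rangle$, and let $Y^\perp$ be the set of elements of $S\setminus Y$ commuting with $Y$. Conjugates of the groups $W_Y$ are *parabolic*, and $Y$ is *spherical* if $W_Y$ is finite.

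Suppose that $S=U\sqcup L\sqcup L^\perp\sqcup U'$, where $L$ is irreducible and spherical with longest element $w_L$, the sets $U,U'$ are nonempty, and no element of $U$ is adjacent to an element of $U'$. Replacing $U'$ by $w_LU'w_L$ gives a new Coxeter generating set. This is an *elementary twist* [BMMN]. It is *relative to* a family $\mathcal C$ of subsets of $W$ if each member of $\mathcal C$ is conjugate into $W_{S\setminus U}$ or $W_{S\setminus U'}$.

A Coxeter generating set $S'$ is *angle-compatible* with $S$ if every spherical subset of $S$ with at most two elements is conjugate to a subset of $S'$. This is an equivalence relation [CP, Appendix A]. The Twist Conjecture [Mu2] asserts that angle-compatible sets differ by elementary twists and a conjugation.

### Previous results

The conjecture was proved for 2-spherical systems [CM], for chordal systems [RT], and for systems admitting no twist [CP]. In type FC it was proved when all twists have $|L|=1$ [HP], and then by Przytycki [P] when all twists of all twist-equivalent generating sets have $|L|\le2$. Fioravanti settled the general case in 2026.

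**Theorem F** ([F, Theorem A]). *If $S,S'$ are angle-compatible, then $S'$ is obtained from $S$ by finitely many elementary twists and a conjugation. The twists can be taken relative to the family of subsets of $S$ that are conjugate to subsets of $S'$.*

He deduced that $\mathrm{Aut}(W)$ is finitely generated. Theorem F gives no bound on the number of twists and says nothing about the relations among them. To my knowledge, finite presentability of $\mathrm{Aut}(W)$ was known only for special classes, such as right-angled groups [Mu1] and groups with finite outer automorphism group [HRT, CP].

### New results

**Theorem A.** *For every Coxeter system $(W,S)$ there is a constant $c$ with the following property. For every Coxeter generating set $S'$ angle-compatible with $S$, there is a sequence of elementary twists $S=S_0,S_1,\dots,S_N$, with $S_N$ conjugate to $S'$, such that:*

1. *$N\le c\cdot\max_{s'\in S'}|s'|$, where $|\cdot|$ is word length with respect to $S$;*
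2. *every subgroup that is parabolic for both $S$ and $S'$ is parabolic for every $S_j$;*
3. *every twist is relative to the family of subsets of $S$ that are conjugate to subsets of $S'$.*

Property (3) alone is Theorem F. The main new assertion is (1). Example 8.2 shows that no sublinear bound holds in general.

The *twist graph* $\mathcal T(W,S)$ has as vertices the conjugacy classes of Coxeter generating sets angle-compatible with $S$. Two distinct classes are joined if they have representatives differing by an elementary twist. The Twist Conjecture says that this graph is connected.

**Theorem B.** *The graph $\mathcal T(W,S)$ is the 1-skeleton of a contractible CW complex on which a finite-index subgroup of $\mathrm{Out}(W)$ acts freely, with finitely many orbits of cells. In particular, all relations among twists follow from relations of bounded length.*

A group has *type F* if it has a finite classifying complex, and *type VF* if a subgroup of finite index has type F.

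**Theorem C.** *For every Coxeter group $W$, the groups $\mathrm{Aut}(W)$ and $\mathrm{Out}(W)$ have type VF. In particular they are finitely presented, of type $F_\infty$, and of finite virtual cohomological dimension.*

All three theorems rest on one statement. For $\varphi\in\mathrm{Aut}(W)$ put $\|\varphi\|=\max_{s\in S}|\varphi(s)|$. Call a subgroup $O\le\mathrm{Out}(W)$ *tame* if it has type VF and, for a word metric on $O$, there is $c$ such that
$$|[\varphi]|_O\le c\|\varphi\|\qquad\text{whenever }[\varphi]\in O.$$
Since $\|\varphi\psi\|\le\|\varphi\|\|\psi\|$, tameness passes to subgroups and overgroups of finite index.

For a family $\mathcal G$ of subsets of $S$, let $A(\mathcal G)$ be the group of automorphisms preserving the conjugacy class of $W_Y$ for every $Y\in\mathcal G$. Put $O(\mathcal G)=A(\mathcal G)/\mathrm{Inn}(W)$.

**Theorem D.** *The group $O(\mathcal G)$ is tame for every $(W,S)$ and every $\mathcal G$.*

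Theorems A and B use Theorem F as an input. Theorems C and D do not use it.

### Method

We restrict automorphisms to an invariant parabolic subgroup $W_X$ and apply induction to the kernel, as Day and Wade do for right-angled Artin groups [DW]. For a minimal choice of $X$, an argument of Mihalik and Tschantz [MT] shows that $W_X$ is a tree of rigid groups. This step is analogous to the "shrubs" of [F]. Automorphisms of such a tree of groups are controlled by the outer space of a free product [GL].

The main difficulty is to decide which automorphisms of $W_X$ extend to $W$. We do this up to finite index, by projecting walls of $W$ to $W_X$ (Sections 3 and 6).

We write $x\lesssim y$ if $x\le cy+c$ for a constant $c$ independent of the element or automorphism under consideration. The word "bounded" is used in the same sense. We write $\mathrm{ad}(g)$ for conjugation by $g$.

## 2. Preliminaries

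### Parabolic subgroups

Let $d(v,w)=|v^{-1}w|$. A *residue* is a coset $hW_I$ with $I\subseteq S$. Its stabiliser under left multiplication is $hW_Ih^{-1}$. Let $Y^\infty$ be the union of the non-spherical irreducible factors of $Y$. We use the following standard facts; see [Da, Chapter 4], [De] and [Kr, §3.1].

**(P1)** A parabolic subgroup of $W$ contained in $W_Y$ is parabolic in $(W_Y,Y)$. If a conjugate of $W_{Y'}$ lies in $W_Y$, then $|Y'|\le|Y|$, with equality only if that conjugate is $W_Y$. Every finite subgroup stabilises a finite residue.

**(P2)** The normaliser $N_W(W_Y)$ acts on $W_Y$ by products of inner automorphisms and permutations of $Y$. If $Y=Y^\infty$, then $N_W(W_Y)=W_Y\times W_{Y^\perp}$ and $Z_W(W_Y)=W_{Y^\perp}$, and $W_Y$ is conjugate into $W_{Y'}$ only if $Y\subseteq Y'$.

**(P3)** The centre of a Coxeter group is finite. Proper parabolic subgroups of an infinite irreducible Coxeter group have infinite index.

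Coxeter groups are residually finite and virtually torsion-free. They act properly and cocompactly on their CAT(0) Davis complexes [Da].

### Roots

Let $\Phi=\Phi^+\sqcup-\Phi^+$ be the root system of the standard geometric representation, with simple roots $\alpha_s$ and bilinear form $B$. Thus $B(\alpha_s,\alpha_t)=-1$ when $st$ has infinite order. Write $r_\beta$ for the reflection in $\beta$, and $\Phi_X$ for the root system of $W_X$. Put
$$\mathrm{Inv}(w)=\{\beta\in\Phi^+:w^{-1}\beta<0\}=\{\beta\in\Phi^+:|r_\beta w|<|w|\}.$$
Then $d(v,w)=|\mathrm{Inv}(v)\,\triangle\,\mathrm{Inv}(w)|$.

Each $w\in W$ has a unique nearest point $\pi(w)\in W_X$. The map $\pi$ is $W_X$-equivariant and 1-Lipschitz, and $\mathrm{Inv}(\pi(w))=\mathrm{Inv}(w)\cap\Phi_X$. In particular, if $r\notin W_X$ is a reflection and $d(w,rw)=1$, then $\pi(rw)=\pi(w)$.

**(R1)** The set $E=\{B(\alpha,\beta):\alpha,\beta\in\Phi\}\cap(-1,1)$ is finite ([BH]; see [BB, §4.5]).

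**(R2)** There is a bound $\nu$ on the size of a set of roots with pairwise products in $(-1,1)$. Indeed, as $\beta$ ranges over such a set, the polynomials $v\mapsto\prod_{t\in E}(B(\beta,v)-t)$ are linearly independent and have bounded degree.

**(R3)** If $B(\alpha,\beta)\le-1$, there are numbers $0=a_0<a_1<a_2<\cdots$ such that every $a_{n+1}\alpha+a_n\beta$ is a root of $\langle r_\alpha,r_\beta\rangle$. (Take $a_1=1$ and $a_{n+1}=2|B(\alpha,\beta)|a_n-a_{n-1}$.) Since inversion sets are finite, any $\alpha,\beta\in\mathrm{Inv}(w)$ satisfy $B(\alpha,\beta)>-1$.

The group $W_X$ permutes $\Phi^+\setminus\Phi_X$.

**Lemma 2.1.** *Every $W_X$-orbit in $\Phi^+\setminus\Phi_X$ contains a root $\alpha$ with $B(\alpha,\alpha_s)\le0$ for all $s\in X$. For any such $\alpha$, put $I=\{s\in X:B(\alpha,\alpha_s)=0\}$. Then the stabiliser of $\alpha$ in $W_X$ is $Z_{W_X}(r_\alpha)=W_I$, and distinct roots $\beta,\beta'$ of the orbit satisfy $B(\beta,\beta')<1$.*

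*In particular, $Z_{W_X}(p)=W_{X\cap p^\perp}$ for $p\in S\setminus X$.*

*Proof.* A root of minimal depth in the orbit has the first property [BB, §4.6]. The functional $f=-B(\alpha,\cdot)$ is $W_I$-invariant and nonnegative on $\Phi_X^+$. For a reduced word $w=s_1\cdots s_m$ in $W_X$, telescoping gives
$$B(\alpha,w\alpha)=1-2\sum_i f(\alpha_{s_i})\,f(s_1\cdots s_{i-1}\alpha_{s_i}).$$
All summands are nonnegative. If $w\notin W_I$, the first $i$ with $s_i\notin I$ gives a positive summand, so $B(\alpha,w\alpha)<1$. Finally, an element of $W_X$ commuting with $r_\alpha$ fixes $\alpha$, since it cannot send $\alpha$ to $-\alpha$. ∎

### Centralisers and conjugators

**Lemma 2.2.** *For $J,P\subseteq S$, the group $Z=Z_W(W_J)\cap W_P$ has type VF and is undistorted in $W$.*

*Proof.* Let $R\subseteq P$ be minimal with $Z\le W_R$. By Lemma 2.1, $J\setminus R$ commutes with $R$. So $Z$ is the centraliser of $J'=J\cap R$ in $W_R$. By (P2), it is the centraliser of the finite group $W_{J'\setminus J'^\infty}$ in $W_{R'}$, where $R'=R\cap(J'^\infty)^\perp$.

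The centraliser of a finite subgroup acts properly and cocompactly on the fixed set of that subgroup in the Davis complex of $W_{R'}$. This fixed set is a nonempty convex subcomplex of the barycentric subdivision. Both claims follow, since $W_{R'}$ is virtually torsion-free and undistorted in $W$. ∎

**Lemma 2.3.** (a) *If $Z_W(W_Y)$ is finite, then $|g|\lesssim\max_{s\in Y}|gsg^{-1}|$ for $g\in W$.*

(b) *Let $X\subseteq S$ be irreducible and non-spherical. If $\varphi\in\mathrm{Aut}(W)$ preserves the conjugacy class of $W_X$, then $\varphi(W_X)=gW_Xg^{-1}$ for some $g$ with $|g|\lesssim\|\varphi\|$.*

*Proof.* (a) The function $x\mapsto\max_{s\in Y}\mathrm{dist}(x,sx)$ on the Davis complex is convex. It is proper, because the centraliser is finite and the action is proper and cocompact. A proper nonnegative convex function grows at least linearly with the distance from a base point $x_0$. Evaluate it at $g^{-1}x_0$.

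(b) Choose a shortest such $g$ and put $x=g^{-1}$. If $\beta\in\mathrm{Inv}(x)$, then $|gr_\beta|<|g|$, so $r_\beta$ does not normalise $W_X$. Thus $\beta\notin\Phi_X$, and the $W_X$-orbit of $\beta$ is infinite by Lemma 2.1 and (P3).

The involutions $y_s=g^{-1}\varphi(s)g$, for $s\in X$, generate $W_X$. So every orbit meeting $\mathrm{Inv}(x)$ contains some $\beta\in\mathrm{Inv}(x)$ with $y_s\beta\notin\mathrm{Inv}(x)$ for some $s$. Then $\beta\in\mathrm{Inv}(x)\setminus\mathrm{Inv}(y_sx)$, a set of size at most $d(x,y_sx)=|\varphi(s)|$. Hence at most $|X|\,\|\varphi\|$ orbits meet $\mathrm{Inv}(x)$. By Lemma 2.1, (R3) and (R2), each meets it in at most $\nu$ roots. Therefore $|g|\le\nu|X|\,\|\varphi\|$. ∎

### Periodic and rigid subsets

Let $\mathrm{Inn}(W)\le A\le\mathrm{Aut}(W)$ and $Y\subseteq S$.

- $Y$ is *$A$-periodic* if the conjugacy class of $W_Y$ has finite $A$-orbit. Equivalently, a finite-index subgroup of $A$ maps $W_Y$ only to parabolic subgroups.
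- $Y$ is *$A$-rigid* if every element of some finite-index subgroup of $A$ agrees on $W_Y$ with an inner automorphism of $W$.

Rigid sets are periodic, and subsets of rigid sets are rigid. Spherical sets are rigid, since $W$ has finitely many conjugacy classes of finite subgroups.

**Lemma 2.4.** *If every two-element subset of $S$ is $A$-periodic, then $A/\mathrm{Inn}(W)$ is finite.*

*Proof.* Pass to a finite-index subgroup preserving the conjugacy class of each generator and of each $W_{\{s,t\}}$. It preserves each irreducible factor of $W$, so we may assume that $W$ is irreducible.

For $\varphi\in A$ choose roots $\beta_s^\varphi$ with reflections $\varphi(s)$. Every root has the form $\pm\varphi(w)\beta_s^\varphi$, and so lies in the span of the $\beta_t^\varphi$. Thus these roots form a basis. Its Gram matrix has entries in the finite set $E\cup\{\pm1\}$.

Suppose that $\varphi$ and $\psi$ give the same Gram matrix. Then $\beta_s^\varphi\mapsto\beta_s^\psi$ defines a linear isometry that conjugates $\varphi(w)$ to $\psi(w)$ for all $w$, and hence preserves $\Phi$. For an irreducible system of finite rank, an isometry preserving $\Phi$ sends the set $\Pi$ of simple roots to $\pm w\Pi$ for some $w\in W$ [HRT, Theorem 4.1]. So $\psi\varphi^{-1}(S)$ is conjugate to $S$. Each Gram matrix therefore accounts for finitely many outer classes. ∎

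## 3. Projections of walls

Fix $X\subseteq S$, with projection $\pi\colon W\to W_X$. For a reflection $r$ put $M_r=\{w\in W:d(w,rw)=1\}$. The next lemma is in the spirit of the wall–residue results of [CMa].

**Lemma 3.1.** *For each reflection $r\notin W_X$ there is a residue $\sigma\subseteq W_X$ with stabiliser $Z_{W_X}(r)$ such that $\pi(M_r)$ lies in the $\nu|E|$-neighbourhood of $\sigma$.*

*Proof.* After conjugating by $W_X$, assume that $r=r_\alpha$, with $\alpha$ and $I$ as in Lemma 2.1. Put $f=-B(\alpha,\cdot)$ and $\sigma=W_I$.

Let $w\in M_r$ and $u=\pi(w)$. Translating by $W_I$, we may assume that $u$ is shortest in $W_Iu$. Replacing $w$ by $rw$ if necessary, we may assume that $\alpha\in\mathrm{Inv}(w)$. We must bound $|u|$.

Each $\beta\in\mathrm{Inv}(u)$ lies in $\Phi_X^+\setminus\Phi_I$, so $f(\beta)>0$. It also lies in $\mathrm{Inv}(w)$, so $f(\beta)<1$ by (R3). Thus $f$ takes at most $|E|$ values on $\mathrm{Inv}(u)$. By (R2) and (R3), it suffices to show that distinct $\beta,\beta'\in\mathrm{Inv}(u)$ with $f(\beta)=f(\beta')$ satisfy $B(\beta,\beta')<1$.

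Suppose that $B(\beta,\beta')\ge1$. Some inversion set $\mathrm{Inv}(x)$ contains exactly one of the two roots, say $\beta$. By (R3), the vectors $\gamma_n=a_{n+1}\beta-a_n\beta'$ are distinct roots in $\Phi_X$. They are positive, since $f(\gamma_n)=(a_{n+1}-a_n)f(\beta)>0$. But $x^{-1}\gamma_n<0$ for every $n$, contradicting the finiteness of $\mathrm{Inv}(x)$. ∎

An *excursion* is a path $a,p_1,\dots,p_n,b$ in $S$ with $n\ge1$, $a,b\in X$ and all $p_i\notin X$. Its *traces* are
$$P_0=\{a\},\qquad P_i=X\cap p_i^\perp\ \ (1\le i\le n),\qquad P_{n+1}=\{b\}.$$

**Proposition 3.2.** *Let $\mathrm{Inn}(W_X)\le Q\le\mathrm{Aut}(W_X)$. Suppose that every element of $Q$ extends to an automorphism of $W$ preserving the set of reflections. Then:*

(a) *For $p\in S\setminus X$, the set $X\cap p^\perp$ is $Q$-periodic.*

(b) *For each excursion and each $\psi\in Q$ there are residues $\sigma_0,\dots,\sigma_{n+1}$ of $W_X$ with $\mathrm{Stab}(\sigma_i)=\psi(W_{P_i})$, such that the minimal distances $d(\sigma_i,\sigma_{i+1})$ are bounded independently of $\psi$.*

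(c) *For each excursion, the set $Y=\{a,b\}\cup P_1^\infty\cup\dots\cup P_n^\infty$ is $Q$-periodic.*

*Proof.* Denote an extension of $\psi$ also by $\psi$.

(a) The group $\psi(W_{X\cap p^\perp})=Z_{W_X}(\psi(p))$ is parabolic by Lemma 2.1.

(b) Put $p_0=a$, $p_{n+1}=b$ and $r_i=\psi(p_i)$. The finite group $\langle r_i,r_{i+1}\rangle$ stabilises a finite residue, which meets both $M_{r_i}$ and $M_{r_{i+1}}$. So these two sets are at bounded distance.

For $1\le i\le n$, take $\sigma_i$ from Lemma 3.1 applied to $r_i$. Put $\sigma_0=\{\pi(w),r_0\pi(w)\}$, where $w\in M_{r_0}$ is nearest to $M_{r_1}$, and define $\sigma_{n+1}$ similarly. The claim follows because $\pi$ is 1-Lipschitz.

(c) Put $L_0=\langle r_0\rangle$, $L_{n+1}=\langle r_{n+1}\rangle$, and $L_i=\psi(W_{P_i^\infty})$ for $1\le i\le n$. Each $L_i$ has bounded index in $\mathrm{Stab}(\sigma_i)$, so the connected graph $L_i\backslash\sigma_i$ has bounded diameter.

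Choose $x_i,y_i\in\sigma_i$ with $d(y_i,x_{i+1})$ bounded, and then $\ell_i\in L_i$ with $d(x_i,\ell_iy_i)$ bounded. Put $h_0=1$ and $h_{i+1}=h_i\ell_i$. Then $d(h_ix_i,h_{i+1}x_{i+1})=d(x_i,\ell_ix_{i+1})$ is bounded. Hence the elements $u_i=x_0^{-1}h_ix_i$ have bounded length.

Since $h_i\in\langle L_0,\dots,L_{i-1}\rangle$, the groups $h_iL_ih_i^{-1}$ generate $\psi(W_Y)$. Therefore
$$x_0^{-1}\psi(W_Y)x_0=\big\langle\, u_i\,(x_i^{-1}L_ix_i)\,u_i^{-1}:0\le i\le n+1\,\big\rangle .$$
Each $x_i^{-1}L_ix_i$ has bounded index in some $W_I$ with $I\subseteq X$. So there are finitely many possibilities for the right-hand side. ∎

## 4. Automorphisms of amalgams

Type F passes to finite-index subgroups and to extensions. A semidirect product of two groups of type VF has type VF, because the normal factor has a characteristic finite-index subgroup of type F. A free product of finitely many groups of type VF has type VF, by the Kurosh theorem.

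### Groups of tuples

Let $G$ be a finitely generated group, generated by subgroups $G_1,\dots,G_k$. Let $K(G)$ be the set of tuples $(\psi;g_1,\dots,g_k)$ such that $\psi\in\mathrm{Aut}(G)$ agrees with $\mathrm{ad}(g_i)$ on $G_i$. It is a group under
$$(\psi;(g_i))\,(\psi';(g_i'))=(\psi\psi';(\psi(g_i')g_i)).$$
The tuples $(\mathrm{ad}(g);g,\dots,g)$ form a normal copy of $G$. Put $\Lambda(G)=K(G)/G$. This group maps to $\mathrm{Out}(G)$, and it is isomorphic to the subgroup of tuples with $g_1=1$. Replacing each $G_i$ by $h_iG_ih_i^{-1}$, provided these conjugates still generate $G$, gives an isomorphic group via $g_i\mapsto\psi(h_i)g_ih_i^{-1}$.

**Lemma 4.1.** *Let $\theta\colon G\to F$ be a homomorphism to a finite group. The tuples with all $\theta(g_i)=1$ satisfy $\theta\psi=\theta$ and form a finite-index subgroup of $K(G)$. In particular, if $G$ is residually finite, so are $K(G)$ and $\Lambda(G)$.*

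*Proof.* The equality $\theta\psi=\theta$ holds on each $G_i$. The group $K(G)$ acts on the finite set $\mathrm{Hom}(G,F)\times F^k$ by $(\eta;(x_i))\cdot(\psi;(g_i))=(\eta\psi;(\eta(g_i)x_i))$. The tuples in question form the stabiliser of $(\theta;1,\dots,1)$. ∎

### Free products

The next proposition combines Nielsen reduction with the method of [GL, §5].

**Proposition 4.2.** *Let $H=H_1*\dots*H_k$, where the $H_i$ have type VF and may be trivial.*

(a) *$K(H)$ is finitely generated, and $(\psi;(g_i))$ has word length $\lesssim\sum|g_i|$.*

(b) *If $k=2$, sending $(h_1,h_2)$ to the tuple with conjugators $h_1,h_2$ gives an isomorphism $H_1\times H_2\to\Lambda(H)$.*

(c) *$\Lambda(H)$ has type VF.*

*Proof.* (a) Measure length in $H$ using a union of finite generating sets of the factors. For $h\in H_j$, let $t_{ij}(h)$ be the tuple whose $i$-th conjugator is $h$ and whose other conjugators are trivial. We allow $i=j$. This tuple is a product of $|h|$ such tuples in which $h$ is a generator or the inverse of one. Right multiplication by $t_{ij}(h)$ replaces $g_i$ by $g_jhg_j^{-1}g_i$ and leaves the other conjugators unchanged.

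If the normal form of $g_i$ ends in a syllable $h\in H_i$, then $t_{ii}(h^{-1})$ deletes that syllable. If the normal form of $g_i$ begins with that of $g_j$ followed by a syllable $h\in H_j$, then $t_{ij}(h^{-1})$ deletes that syllable. Each move costs $|h|$ generators and lowers $\sum|g_i|$ by at least $|h|$. It remains to show that all $g_i$ are trivial when no move applies.

In that case no $g_j$ ends in an $H_j$-syllable. Let $D_j$ be the set of elements whose normal form begins with that of $g_j$ followed by an $H_j$-syllable. No $g_i$ lies in any $D_j$, and it follows that the $D_j$ are pairwise disjoint. None of them contains $1$. For $1\ne h\in H_j$, the element $\psi(h)=g_jhg_j^{-1}$ maps $H\setminus D_j$ into $D_j$ by left multiplication. By ping-pong, $\psi(w)\in\bigcup_jD_j$ for every $w\ne1$. Since $\psi$ is onto, every $g_i$ is trivial.

(b) The map is an injective homomorphism. Its image contains the classes of all $t_{ij}(h)$: for instance, the conjugators $(h,1)$ and $(1,h^{-1})$ define the same class.

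(c) If $k=1$, then $\Lambda(H)$ is trivial. If $k\ge2$ and a factor, say $H_k$, is trivial, then forgetting $g_k$ is a split surjection on the tuples with $g_1=1$, with kernel isomorphic to $H$. By induction we may assume that $k\ge2$ and all factors are nontrivial.

Consider the spine of the outer space of this free product. Its vertices are the minimal $H$-trees with trivial edge stabilisers whose nontrivial vertex stabilisers are exactly the conjugates of the $H_j$, and in which vertices with trivial stabiliser have valence at least 3. Its simplices are chains of collapses. The spine is contractible, and the image of $\Lambda(H)$ in $\mathrm{Out}(H)$ acts on it with finitely many orbits of simplices ([GL]; see also [DW, §5]). The factors need not be freely indecomposable.

Let $T$ be such a tree, and let $v_j$ be the vertex fixed by $H_j$. The quotient $T/H$ is a finite tree. Call the images of the $v_j$ *marked*. All leaves are marked. So an element of $\Lambda(H)$ fixing $T$ acts trivially on $T/H$, and fixes every collapse of $T$. Thus the stabiliser of a simplex is the stabiliser of its largest tree, and it fixes the simplex pointwise.

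Choose representatives $e$ of the $d_j$ orbits of $H_j$ on the edges at $v_j$. A tuple fixing $T$ determines a unique $\psi$-equivariant automorphism $f$ of $T$. We have $f(e)=g_jh_{j,e}e$ for unique $h_{j,e}\in H_j$. The elements $h_{j,e}^{-1}$ define a homomorphism
$$\mathrm{Stab}_{\Lambda(H)}(T)\longrightarrow\prod_jH_j^{d_j}.$$
It is injective. Indeed, if all $h_{j,e}$ are trivial, then $f$ agrees with an element of $H$ on the star of each vertex, namely with $g_j$ at $v_j$. These elements coincide because edge stabilisers are trivial. It is also surjective. To realise a single coordinate $h\in H_j$ at $e$, lift $T/H$ to a subtree containing $e$, take the vertex groups of this subtree as the factors, and use conjugator $h$ for the factors beyond $e$ and $1$ for the others.

Choose normal finite-index subgroups $H_j^0\le H_j$ of type F, and let $\theta\colon H\to\prod_j H_j/H_j^0$ be the natural map. By Lemma 4.1, the tuples with all $\theta(g_i)=1$ define a finite-index subgroup $\Lambda^0\le\Lambda(H)$.

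Suppose that such a tuple fixes $T$. For each edge $\varepsilon$ write $f(\varepsilon)=g_\varepsilon\varepsilon$ with $g_\varepsilon\in H$. Since $\theta\psi=\theta$, the value $\theta(g_\varepsilon)$ depends only on the image of $\varepsilon$ in $T/H$. These values agree on all edges at an unmarked vertex. On the edge $e$ at $v_j$ the value is $\theta(h_{j,e})$. Following a path in $T/H$ from $v_j$ through $e$ to the next marked vertex, we see that $\theta(h_{j,e})$ lies in two different direct factors. Hence $h_{j,e}\in H_j^0$.

So each simplex stabiliser in $\Lambda^0$ has finite index in some $\prod_j(H_j^0)^{d_j}$, and has type F. Since the spine is contractible and there are finitely many orbits of simplices, $\Lambda^0$ has type F [Ge, Theorem 7.3.4]. ∎

### Coxeter amalgams

A *decomposition* of a Coxeter system $(G,X)$ is a finite tree $\Theta$ with subsets $V_1,\dots,V_k\subseteq X$, called *bags*, at its vertices, such that:

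- the bags containing any given generator form a nonempty subtree;
- any two adjacent generators lie in a common bag.

Then $G$ is the fundamental group of the tree of groups with vertex groups $G_i=\langle V_i\rangle$. Its edge groups are generated by the *edge sets* $V_i\cap V_j$, for neighbouring $i,j$. We regard $\Theta$ as a fundamental domain in the Bass–Serre tree $T$, with vertices $v_i$. By Helly's property for trees, a set lies in a bag as soon as each of its pairs does.

The decomposition is *reduced* if $k\ge2$ and no bag is contained in another. In that case $k\le|X|$, each leaf bag has an element lying in no other bag, and $G_i$ fixes no vertex of $T$ except $v_i$. In particular $Z_G(G_i)=Z(G_i)$ is finite.

**Proposition 4.3.** *Consider a reduced decomposition whose edge groups are all conjugate in $G$. Let $C$ be one of them.*

(a) *$\Lambda(G)$ has type VF, and $\Lambda(G)\to\mathrm{Out}(G)$ has finite kernel.*

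(b) *For $(\psi;(g_i))\in K(G)$ we have $|g_i|\lesssim\|\psi\|$, and the class of the tuple has length $\lesssim\|\psi\|$ in $\Lambda(G)$.*

(c) *Suppose $k=2$ and put $Z_i=Z_{G_i}(C)$. For $z_i\in Z_i$, let $\tau(z_1,z_2)$ be the automorphism equal to $\mathrm{ad}(z_i)$ on $G_i$. Then $(z_1,z_2)\mapsto(\tau(z_1,z_2);z_1,z_2)$ induces a homomorphism $Z_1\times Z_2\to\Lambda(G)$ with finite kernel and finite-index image.*

*Proof.* The kernel in (a) is finite because each $Z_G(G_i)$ is. The bound on $|g_i|$ is Lemma 2.3(a).

Let $N=N_G(C)$, and let $T^C$ be the subtree fixed by $C$. By (P1), every edge of $T^C$ has stabiliser exactly $C$. So each $G$-orbit of edges meets $T^C$ in exactly one $N$-orbit. Thus $T^C/N$ is a connected graph with $k-1$ edges that maps onto $\Theta$, and this map must be an isomorphism.

Lifting $T^C/N$ to $T^C$ expresses $G$ as the amalgam of conjugates $G_i'=h_iG_ih_i^{-1}$ over the common subgroup $C$. It also gives
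$$H:=N/C=H_1*\dots*H_k,\qquad H_i=N_{G_i'}(C)/C.$$
When $k=2$ we take $h_i=1$. By (P2) and (P3), the map $Z_{G_i'}(C)\to H_i$ has finite kernel and finite-index image. So $H_i$ has type VF by Lemma 2.2.

Represent $\Lambda(G)$ by tuples for the groups $G_i'$ with first conjugator $1$. Such a tuple fixes $C$ pointwise, so all its conjugators lie in $Z_G(C)$. Reduction modulo $C$ defines a homomorphism $\Lambda(G)\to\Lambda(H)$. Its kernel is finite because $Z(C)$ is.

We claim that its image has finite index. The map $\theta\colon H\to\mathrm{Out}(C)$ has finite image, and its kernel is the image of $Z_G(C)$. Take a tuple for $H$ with first conjugator $1$ and all conjugators in $\ker\theta$. Lift the conjugators to $Z_G(C)$, keeping the first equal to $1$. This defines an endomorphism of $G$. Do the same for the inverse tuple. Both composites act on each $G_i'$ by conjugation by an element of $Z(C)$, so they are automorphisms. Hence the lift is an automorphism, and Lemma 4.1 proves the claim.

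Since $\Lambda(G)$ is residually finite, (a) follows from Proposition 4.2(c). Part (c) follows from Proposition 4.2(b).

For (b), put $g_i'=\psi(h_i)g_ih_i^{-1}$. The normalised conjugators $(g_1')^{-1}g_i'$ have length $\lesssim\|\psi\|$ in $G$. By Lemma 2.2 the same holds in $Z_G(C)$, and hence in $H$. Now apply Proposition 4.2(a) and the fact that $\Lambda(G)\to\Lambda(H)$ is a quasi-isometry. ∎

## 5. Minimal non-rigid systems

The following observation goes back to [MT].

**Lemma 5.1.** *Let $(G,X)$ be a Coxeter system, and let $G$ act on a tree without inversions. Suppose that $V\subseteq X$ has no common fixed vertex. Then $V=V'\cup V''$ for proper subsets $V',V''$ such that $V'\cap V''$ fixes an edge, and every subset of $V$ with a common fixed vertex lies in $V'$ or $V''$.*

*Proof.* By Helly's property, two elements of $V$ have disjoint fixed subtrees. Choose an edge separating these subtrees. Let $V'$ and $V''$ consist of the elements of $V$ that fix a vertex on one side, respectively the other side, of this edge. ∎

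**Proposition 5.2.** *Let $(G,X)$ be a Coxeter system and $\mathrm{Inn}(G)\le Q\le\mathrm{Aut}(G)$. Suppose that $X$ is not $Q$-rigid, but every $Q$-periodic proper subset of $X$ is $Q$-rigid. Then $X$ is irreducible and non-spherical. Moreover, it has a reduced decomposition with conjugate edge groups such that a subset is $Q$-rigid if and only if it lies in a bag.*

*Proof.* Let $Q_0\le Q$ be the finite-index subgroup acting by a conjugation on each rigid subset. It preserves each irreducible factor of $G$. If $X$ were reducible, all factors would therefore be rigid, and so would $X$. Thus $X$ is irreducible, and it is not spherical because it is not rigid.

Call $X'\cap X''$ a *separator* if $X=X'\cup X''$, both subsets are proper, and every rigid set lies in one of them. Such a pair is a reduced decomposition. By Lemma 2.4 some pair $\{a,b\}$ is not periodic, so $X\setminus\{a,b\}$ is a separator. Choose a separator $J$ of minimal size and put $C=\langle J\rangle$.

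*Step 1: $J$ is periodic.* Let $J'$ be a separator and $\psi\in Q_0$. Let $G$ act through $\psi^{-1}$ on the Bass–Serre tree belonging to $J'$. Rigid sets have fixed vertices for this action. By Lemma 5.1, $\psi(\langle J'\rangle)$ contains a conjugate of $\langle J''\rangle$ for some separator $J''$.

Applying this first to $\psi$ and then to $\psi^{-1}$, we find separators $J_1,J_2$ and elements $g,h\in G$ with
$$C\ \supseteq\ \psi^{-1}(g\langle J_1\rangle g^{-1})\ \supseteq\ h\langle J_2\rangle h^{-1}.$$
By (P1) and the minimality of $|J|$, both inclusions are equalities. So $\psi(C)$ is parabolic, and $J$ is periodic. Consequently every subset of $X$ generating a conjugate of $C$ is periodic and proper, hence rigid.

*Step 2: the bags.* Consider the reduced decompositions in which every rigid set lies in a bag and every edge group is conjugate to $C$. Choose one with the largest number of bags.

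Suppose that $\psi(G_i)$ has no fixed vertex in $T$, for some $i$ and some $\psi\in Q_0$. Lemma 5.1, for the action through $\psi$, gives $V_i=V'\cup V''$. Here $\langle V'\cap V''\rangle$ is conjugate into $\psi^{-1}(C)$, and hence into $C$. Every rigid subset of $V_i$, and in particular every incident edge set, lies in $V'$ or $V''$.

Replace the vertex $i$ by an edge with bags $V'$ and $V''$, and attach each old edge to a side containing its edge set. The result is a decomposition. Taking the unions of the bags on the two sides of the new edge shows that $V'\cap V''$ is a separator. By minimality it generates a conjugate of $C$. All edge sets now have size $|J|$ and all bags are larger, so the new decomposition is reduced. This contradicts maximality.

So every element of $Q_0$ maps vertex stabilisers of $T$ into vertex stabilisers. None of these stabilisers properly contains another, so $Q_0$ permutes them. Thus each bag is periodic and proper, hence rigid. ∎

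## 6. The image of a restriction map

In this section $\mathcal G$ contains all $A$-periodic subsets of $S$, where $A=A(\mathcal G)$. In particular, $A$ preserves the set of reflections. We assume that $S$ is not $A$-rigid, and we choose a minimal $X\in\mathcal G$ that is not $A$-rigid.

Put $G=W_X$ and $A_X=\{\varphi\in A:\varphi(G)=G\}$, so that $A=\mathrm{Inn}(W)A_X$. Let $Q\le\mathrm{Aut}(G)$ consist of the restrictions of the elements of $A_X$, and put $\overline Q=Q/\mathrm{Inn}(G)$.

By (P1), a set $Y\subseteq X$ is $A$-periodic if and only if it is $Q$-periodic. The same holds for rigidity. A $Q$-rigid set is clearly $A$-rigid. Conversely, let $Y$ be $A$-rigid. Then $Y$ is $Q$-periodic. So, up to $\mathrm{Inn}(G)$, the elements of a finite-index subgroup of $Q$ act on $W_Y$ as elements of $N_W(W_Y)$. By (P2), $Y$ is $Q$-rigid.

Proposition 5.2 therefore applies. Fix the decomposition it provides, with bags $V_i$, vertex groups $G_i$, tree $T$ and an edge group $C$. Let $Q_0\le Q$ be the finite-index subgroup acting by a conjugation on each $G_i$. Our goal is to determine $\overline Q$ up to finite index.

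### Coning

Define a Coxeter system $(\widehat W,\widehat S)$ with $\widehat S=S\sqcup\{c_Y:Y\in\mathcal G\}$. The new generator $c_Y$ commutes with $Y$ and is adjacent to no other generator.

Each $\varphi\in A$ extends to a reflection-preserving automorphism of $\widehat W$: if $\varphi(W_Y)=gW_Yg^{-1}$, send $c_Y$ to $gc_Yg^{-1}$. Conversely, since $W_Y=Z_W(c_Y)$, we have:

**(C)** If an automorphism of $\widehat W$ and its inverse both send each element of $\widehat S$ to a $G$-conjugate of itself, then its restriction to $W$ belongs to $A_X$.

For the rest of this section, paths and the symbol $\perp$ refer to $\widehat S$. Put $\Omega=\widehat S\setminus(X\cup X^\perp)$. For $p\in\Omega$, the proper subset $X\cap p^\perp$ of $X$ is periodic by Proposition 3.2(a), so it lies in a bag.

A *bridge* is an excursion $a,p_1,\dots,p_n,b$ with all $p_i\in\Omega$, such that no bag contains both $a$ and $b$. The only periodic subset of $X$ lying in no bag is $X$ itself. So Proposition 3.2(c) gives, for every bridge,
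$$X=\{a,b\}\cup P_1^\infty\cup\dots\cup P_n^\infty.\tag{6.1}$$

### The case without bridges

**Proposition 6.1.** *Suppose that there is no bridge. Then there are a cover $\widehat S=U_1\cup\dots\cup U_k$ with $V_i\subseteq U_i$, and a homomorphism $\lambda\colon K(G)\to A_X$, such that $\lambda(\psi;(g_i))$ agrees with $\mathrm{ad}(g_i)$ on $S\cap U_i$. The image of $\Lambda(G)$ in $\mathrm{Out}(G)$ is a finite-index subgroup of $\overline Q$.*

*Proof.* Let $D$ be a connected component of $\Omega$. Any two elements of $X$ adjacent to $D$ lie in a common bag. So all such elements lie in one bag, to which we assign $D$. Let $U_i$ be the union of $V_i$, $X^\perp$ and the components assigned to $V_i$.

The $U_i$ form a decomposition of $\widehat S$ over the same tree $\Theta$, with edge sets $(V_i\cap V_j)\cup X^\perp$. For a tuple $(\psi;(g_i))$, the element $g_j^{-1}g_i\in G$ centralises this edge set. Hence conjugating each $U_i$ by $g_i$ defines an endomorphism of $\widehat W$. This construction respects products, so it yields automorphisms. By (C) it defines $\lambda$.

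Thus the image of $\Lambda(G)$ lies in $\overline Q$. It contains the image of $Q_0$, so it has finite index. ∎

### The case with bridges

**Lemma 6.2.** *Let $P\subseteq V_i$, and suppose that some bag does not contain $P^\infty$. Let $\psi\in Q_0$, with $\psi(G_i)=gG_ig^{-1}$. Then every residue of $G$ with stabiliser $\psi(W_P)$ is contained in $gG_i$.*

*Proof.* If $W_P$ were conjugate into $C$, then by (P2) the set $P^\infty$ would lie in every edge set, and so in every bag. Since $\psi$ preserves the conjugacy class of $C$, the group $\psi(W_P)$ fixes no edge of $T$. Its only fixed vertex is therefore $gv_i$.

Let the residue be $hW_I$. Then $W_I$ fixes only $h^{-1}gv_i$. Each generator fixes a vertex of $\Theta$, so $W_I$ also fixes the vertex of $\Theta$ nearest to $h^{-1}gv_i$. Thus $h^{-1}gv_i$ lies in $\Theta$ and equals $v_i$. It follows that $h\in gG_i$ and $W_I\le G_i$. ∎

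**Lemma 6.3.** *If there is a bridge, then $k=2$.*

*Proof.* We first find a bridge and bags $V,V'$ with
$$P_0,\dots,P_{n-1}\subseteq V,\qquad P_n,P_{n+1}\subseteq V'.$$
Take a bridge with $n$ minimal. If $n\ge2$, then by minimality and Helly's property the elements of $X$ adjacent to one of $p_1,\dots,p_{n-1}$ lie in a bag, and so do those adjacent to $p_n$. If $n=1$ and $P_1\cup\{b\}$ lies in a bag, we are also done. Otherwise, since $P_1$ lies in a bag, some $a'\in P_1$ shares no bag with $b$. We then use the bridge $b,p_1,a'$.

By (6.1), $X=V\cup V'$. So $\Theta$ has no leaves other than $V$ and $V'$. It is a path, whose bags we number in order as $V=V_1,\dots,V_k=V'$.

Suppose that $k\ge3$. Then $V_1\setminus V_k$ contains the disjoint nonempty sets $V_1\setminus V_2$ and $V_2\setminus V_k$, so it has at least two elements. Likewise $|V_k\setminus V_1|\ge2$. By (6.1), we have $P_i^\infty\not\subseteq V_k$ for some $1\le i\le n-1$, and $P_n^\infty\not\subseteq V_1$.

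Let $\psi\in Q_0$, with $\psi(G_j)=g_jG_jg_j^{-1}$, and take residues $\sigma_j$ as in Proposition 3.2(b). Lemma 6.2 gives $\sigma_i\subseteq g_1G_1$ and $\sigma_n\subseteq g_kG_k$. For $j\le n-1$, the stabiliser of $\sigma_j$ is transitive on $\sigma_j$ and preserves $g_1G_1$. So the distance to $g_1G_1$ is constant on $\sigma_j$. Moving along the chain from $\sigma_i$ to $\sigma_n$, we see that $d(g_1G_1,g_kG_k)$ is bounded.

Hence the pairs $(\psi(G_1),\psi(G_k))$ fall into finitely many conjugacy classes. So every $\psi$ in some finite-index subgroup of $Q_0$ preserves both $G_1$ and $G_k$, after composition with an inner automorphism.

For such $\psi$, let $v$ be the unique vertex fixed by $\psi(G_2)$. It lies in the orbit of $v_2$. Since $V_2\subseteq V_1\cup V_k$, each element of $\psi(V_2)$ fixes $v$ and one of $v_1,v_k$, and so it fixes the median of these three vertices. Therefore $v$ is the median. It lies on $[v_1,v_k]=\Theta$, so $v=v_2$ and $\psi(G_2)=G_2$.

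Thus $V_1\cup V_2$ is periodic. It is a proper subset of $X$ lying in no bag, which is a contradiction. ∎

**Proposition 6.4.** *Suppose that there is a bridge, so that $G=G_1*_CG_2$. Let $Z_i$ and $\tau$ be as in Proposition 4.3(c). There are subgroups $Z_i'\le Z_i$ and homomorphisms $\lambda_i\colon Z_i'\to A_X$ such that:*

(a) *$Z_i'$ has type VF and is undistorted in $G$;*

(b) *$\lambda_i(z)$ sends each $s\in S$ to $s$ or $zsz^{-1}$, and $\lambda_1(z)|_G=\tau(z,1)$, $\lambda_2(z)|_G=\tau(1,z)$;*

(c) *$\tau$ induces a homomorphism $Z_1'\times Z_2'\to\overline Q$ with finite kernel and finite-index image.*

*Proof.* Put $J=V_1\cap V_2$, so that $C=W_J$. Call a bridge from $a\in V_1\setminus J$ to $b\in V_2\setminus J$ *tight* if no $p_i$ with $i\ge2$ is adjacent to an element of $V_1\setminus J$. Let $\Sigma$ be the set of vertices $p_1$ of tight bridges, and let $Z_1'$ be the centraliser of $\Sigma$ in $Z_1$. Lemmas 2.1 and 2.2 give (a) for $Z_1'$.

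The set $J\cup X^\perp\cup\Sigma$ separates $V_1\setminus J$ from $V_2\setminus J$ in $\widehat S$, since a shortest path avoiding it would be a tight bridge. This set is centralised by $Z_1'$. For $z\in Z_1'$, conjugate by $z$ those components of its complement that meet $V_1\setminus J$, and fix all other generators. This defines a homomorphism $Z_1'\to\mathrm{Aut}(\widehat W)$, and (C) gives $\lambda_1$. Define $Z_2'$ and $\lambda_2$ symmetrically. This proves (a) and (b).

Let $\widetilde Q=\{(z_1,z_2)\in Z_1\times Z_2:\tau(z_1,z_2)\in Q\}$. It contains $Z_1'\times Z_2'$. By Proposition 4.3, it maps to $\overline Q$ with finite kernel and finite-index image. By symmetry and the finiteness of $\Sigma$, part (c) follows from this claim.

**Claim.** *For each tight bridge, $z_1$ commutes with $p_1$ for all $(z_1,z_2)$ in a finite-index subgroup of $\widetilde Q$.*

*Step 1: reduction.* Suppose first that $V_1\setminus J=\{a\}$. A finite-index subgroup of $Z_1$ fixes $\alpha_j$ for all $j\in J$. A nontrivial element $z$ of this subgroup sends $\alpha_a$ to a negative root outside $\Phi_J$. Considering coefficients of $\alpha_a$, we get $\mathrm{Inv}(z^{-1})=\Phi^+_{V_1}\setminus\Phi_J$, which determines $z$. So $Z_1$ is finite and the claim is trivial.

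We may therefore assume that $|V_1\setminus J|\ge2$. Tightness gives $P_i\subseteq V_2$ for $i\ge2$. By (6.1), the set $P:=P_1^\infty$ contains an element of $V_1\setminus J$. Using this element in place of $a$ and applying (6.1) again, we obtain
$$V_1\setminus J\subseteq P.\tag{6.2}$$
Since $P_1$ lies in a bag, it follows that $P_1\subseteq V_1$.

*Step 2: locating $\sigma_1$.* Let $\psi=\tau(z_1,z_2)\in Q$, and take residues $\sigma_i$ as in Proposition 3.2(b). By Lemma 6.2, $\sigma_1\subseteq G_1$. We show that $d(\sigma_1,C)$ is bounded. Let $\rho\colon G\to G_1$ be the nearest-point projection, and consider the 1-Lipschitz function $\delta(x)=d(\rho(x),C)$.

For $i\ge2$, the function $\delta$ is constant on $\sigma_i$. Indeed, two points of $\sigma_i$ at distance 1 have the form $x,rx$, with $r$ a reflection in $\mathrm{Stab}(\sigma_i)\le G_2$. Either $r\notin G_1$ and $\rho(rx)=\rho(x)$, or $r\in C$ and $\rho(rx)=r\rho(x)$.

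Next, $\delta$ vanishes on $\sigma_{n+1}$. Let $e=[v_1,v_2]$ and $x\in\sigma_{n+1}$. Since $x^{-1}\psi(b)x\in X$, the reflection $\psi(b)\in G_2\setminus C$ fixes an endpoint of $xe$. That endpoint lies on the $v_2$-side of $e$. As $y$ runs along a geodesic from $x$ to $\rho(x)$, consecutive edges $ye$ share a vertex, and the last one contains $v_1$. So $ye=e$ for some such $y$. Then $y\in C\subseteq G_1$, which forces $y=\rho(x)$. Thus $\delta(x)=0$.

Moving back along the chain, we find a point of $\sigma_1$ at which $\delta$ is bounded. Since $\sigma_1\subseteq G_1$, the distance $d(\sigma_1,C)$ is bounded.

*Step 3: conclusion.* By Step 2, the subgroups $z_1W_{P_1}z_1^{-1}=\mathrm{Stab}(\sigma_1)$ fall into finitely many $C$-conjugacy classes. The group $\widetilde Q$ acts on $C$-conjugacy classes of subgroups through $z_1$. So on a finite-index subgroup of $\widetilde Q$ we have $z_1\in C\,N_{G_1}(W_{P_1})$. By (P2) and (6.2),
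$$N_{G_1}(W_{P_1})\le N_{G_1}(W_P)=W_{V_1\cap P^\perp}\times W_P\subseteq C\,W_P.$$
Thus $z_1\in CW_P$. Write $z_1=\gamma u$, with $\gamma\in C$ and $u$ shortest in $Cz_1$. Then $u\in W_P$, because $Cz_1$ meets $W_P$, and $|z_1|=|\gamma|+|u|$.

By (P2), reduced words for $z_1$ involve no letter of $J^\infty$. Hence $\gamma$ lies in the finite group $W_{J\setminus J^\infty}$. So the elements $z_1$ lie in finitely many cosets of $W_P$, and on a further finite-index subgroup we have $z_1\in W_P$. Since $P\subseteq p_1^\perp$, this proves the claim. ∎

## 7. Proofs of Theorems D and C

*Proof of Theorem D.* We use downward induction on $|\mathcal G|$. Adding all periodic subsets to $\mathcal G$ replaces $O=O(\mathcal G)$ by a finite-index subgroup. So we may assume that $\mathcal G$ contains them. If $S$ is rigid, then $O$ is finite and hence tame. Otherwise we are in the setting of Section 6.

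Since $X$ is irreducible and non-spherical, (P2) shows that restriction gives a well-defined surjection $\mathrm{res}\colon O\to\overline Q$. Let $O'$ be its kernel. Let $\mathcal G'$ be the union of $\mathcal G$ and the family of all subsets of $X$. Lemma 2.4, applied in $G$, shows that $\mathcal G'\ne\mathcal G$ and that $O'$ has finite index in $O(\mathcal G')$. By induction, $O'$ is tame.

When estimating the length of $[\varphi]\in O$, we may assume that $\varphi\in A_X$: by Lemma 2.3(b), this multiplies $\|\varphi\|$ by at most a constant. Put $\psi=\varphi|_G$, so that $\|\psi\|\le\|\varphi\|$.

*Case 1: there is no bridge.* The homomorphism $\lambda$ of Proposition 6.1 sends the normal subgroup $G\le K(G)$ to inner automorphisms. So it induces a lift $\Lambda(G)\to O$ of the map $\Lambda(G)\to\overline Q$.

Choose a finite-index subgroup $\Gamma\le\Lambda(G)$ of type F. It is torsion-free, so it embeds in $\overline Q$, with finite index. Thus $\mathrm{res}^{-1}(\Gamma)\cong O'\rtimes\Gamma$ has finite index in $O$ and has type VF.

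Let $[\varphi]$ belong to this subgroup. Then $\psi$ is part of a tuple $\kappa=(\psi;(g_i))$. By Proposition 4.3(b), both $|g_i|$ and $|[\lambda(\kappa)]|_O$ are $\lesssim\|\varphi\|$. The automorphism $\varphi'=\varphi\lambda(\kappa)^{-1}$ is the identity on $G$. The conjugators of $\kappa^{-1}$ are $\psi^{-1}(g_i)^{-1}$, so
$$\varphi'(s)=g_i^{-1}\varphi(s)g_i\qquad(s\in S\cap U_i).$$
Hence $\|\varphi'\|\lesssim\|\varphi\|$. Since $[\varphi']\in O'$ and $O'$ is tame, we get $|[\varphi]|_O\lesssim\|\varphi\|$.

*Case 2: there is a bridge.* Choose finite-index subgroups $\Gamma_i\le Z_i'$ of type F. By Proposition 6.4, $\Gamma_1\times\Gamma_2$ embeds in $\overline Q$ with finite index. Using $\lambda_1$ and $\lambda_2$, we get
$$\mathrm{res}^{-1}(\Gamma_1\times\Gamma_2)\cong(O'\rtimes\Gamma_1)\rtimes\Gamma_2.$$
This group has finite index in $O$ and has type VF.

Let $[\varphi]$ belong to it, and write $\psi=\mathrm{ad}(h)\tau(z_1,z_2)$ with $h\in G$ and $z_i\in\Gamma_i$. Apply Proposition 4.3(b) to the tuple $(\psi;hz_1,hz_2)$. Since $Z_1\times Z_2\to\Lambda(G)$ is a quasi-isometry, we obtain $|z_i|\lesssim\|\varphi\|$, and then $|h|\lesssim\|\varphi\|$. As $Z_i'$ is undistorted, also $|[\lambda_i(z_i)]|_O\lesssim\|\varphi\|$.

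Put $\varphi_0=\mathrm{ad}(h^{-1})\varphi$, and $\varphi_i=\varphi_{i-1}\lambda_i(z_i)^{-1}$ for $i=1,2$. The automorphism $\varphi_{i-1}$ fixes $z_i$. So for $s\in S$, the element $\varphi_i(s)$ equals $\varphi_{i-1}(s)$ or $z_i^{-1}\varphi_{i-1}(s)z_i$. Hence $\|\varphi_2\|\lesssim\|\varphi\|$. Since $[\varphi_2]\in O'$, we conclude as in Case 1. ∎

*Proof of Theorem C.* For $\mathrm{Out}(W)$ take $\mathcal G=\emptyset$. For $\mathrm{Aut}(W)$, assume $W\ne1$ and consider the Coxeter group $W*\langle t\rangle$, where $t^2=1$, with $\mathcal G=\{S,\{t\}\}$. Extending automorphisms by $t\mapsto t$ gives a homomorphism $\mathrm{Aut}(W)\to O(\mathcal G)$.

It is injective, because an element normalising $W$ and centralising $t$ is trivial. It is surjective: modulo its image, every class is represented by an automorphism acting by conjugation on both free factors, and such classes lie in the image by Proposition 4.2(b). Now apply Theorem D. ∎

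## 8. Proofs of Theorems A and B

Let $\mathcal C\subseteq\mathcal G$ be families of subsets of $S$. Assume that $\mathcal C$ is closed under taking subsets and contains all spherical sets with at most two elements.

Define a graph $\Delta$ as follows. Its vertices are the classes $[R]\in\mathcal T(W,S)$ such that $W_Y$ is $R$-parabolic for all $Y\in\mathcal G$. Its edges are given by the twists relative to $\mathcal C$. Let $\mathcal V$ be the set of vertices $[R]$ of $\Delta$ such that every member of $\mathcal C$ is conjugate to a subset of $R$.

Each $Y\in\mathcal C$ is $A(\mathcal G)$-rigid, by Lemma 2.4 applied in $W_Y$. So the classes that act by a conjugation on each member of $\mathcal C$ form a finite-index subgroup $O_0\le O(\mathcal G)$. This group acts on $\Delta$ and preserves $\mathcal V$.

**Lemma 8.1.** *The set $\mathcal V$ is a finite union of $O_0$-orbits, and it lies in one connected component of $\Delta$.*

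*Proof.* For $[R]\in\mathcal V$ and $Y\in\mathcal G$, choose $R_Y\subseteq R$ and $g_Y\in W$ with $\langle R_Y\rangle=g_YW_Yg_Y^{-1}$. By Theorem F we have $|R|=|S|$. The finite entries of the Coxeter matrix of $R$ are bounded by the maximal order of a finite subgroup of $W$. So the Coxeter matrix of $R$, together with the indexed subsets $R_Y$, has finitely many isomorphism types. Two generating sets of the same type differ by an element of $A(\mathcal G)$. This proves the first claim.

For the second, form the coned system $(\widehat W,\widehat S)$ for $\mathcal G$, as in Section 6. The set
$$\widehat R=R\cup\{g_Yc_Yg_Y^{-1}:Y\in\mathcal G\}$$
is a Coxeter generating set of $\widehat W$. It is angle-compatible with $\widehat S$: each $s\in Y$ is $W_Y$-conjugate to an element of $g_Y^{-1}R_Yg_Y$ by (P1), so $\{s,c_Y\}$ is conjugate to a subset of $\widehat R$. Theorem F gives twists $\widehat S=\widehat S_0,\dots,\widehat S_m$, relative to $\mathcal C$, with $\widehat S_m$ conjugate to $\widehat R$.

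Let $q\colon\widehat W\to W$ be the retraction killing all $c_Y$. Twists preserve the conjugacy classes of generators and of adjacent pairs. So $\widehat S_j$ contains exactly one conjugate of each $c_Y$, which we call a cone generator, and each cone generator commutes with all its neighbours. The cone generators normally generate $\ker q$. Hence $q$ maps the other elements of $\widehat S_j$ bijectively, preserving the Coxeter matrix, onto a Coxeter generating set $S_j$ of $W$.

The centraliser of a cone generator is generated by it and its neighbours in $\widehat S_j$. Its image under $q$ is therefore $S_j$-parabolic. For the conjugate of $c_Y$, this image is conjugate to $W_Y$. So every $W_Y$ with $Y\in\mathcal G$ is $S_j$-parabolic.

Finally, consider the irreducible spherical set $L$ of the twist from $\widehat S_j$ to $\widehat S_{j+1}$. If $L$ contains a cone generator, then $L$ is a singleton and $S_{j+1}=S_j$. Otherwise the twist projects to an elementary twist relative to $\mathcal C$, unless one of its two sides consists only of cone generators. In that case $S_{j+1}$ is conjugate to $S_j$. Thus the classes $[S_j]$ give a path in $\Delta$ from $[S]$ to $[R]$. ∎

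*Proof of Theorem A.* Given $S'$, let $\mathcal G$ consist of the $Y\subseteq S$ with $W_Y$ parabolic for $S'$. Let $\mathcal C$ consist of the $Y\subseteq S$ conjugate to subsets of $S'$. There are finitely many possible pairs $(\mathcal G,\mathcal C)$, so constants may depend on this pair.

Choose generating sets $R_1,\dots,R_m$ representing the $O_0$-orbits in $\mathcal V$. Then $S'=\varphi(R_j)$ for some $j$ and some $\varphi$ with $[\varphi]\in O_0$. Expressing the elements of $S$ as words in $R_j$ gives $\|\varphi\|\lesssim\max_{s'\in S'}|s'|$.

By Theorem D, the group $O_0$ is tame. By Lemma 8.1, each of its finitely many generators moves $[S]$ a finite distance in $\Delta$, and each $d_\Delta([S],[R_j])$ is finite. Therefore
$$d_\Delta([S],[S'])\le d_\Delta([S],[\varphi(S)])+d_\Delta([S],[R_j])\lesssim|[\varphi]|_{O_0}\lesssim\|\varphi\|\lesssim\max_{s'\in S'}|s'|.$$
A shortest path in $\Delta$ gives a sequence of twists starting at $S$ with properties (1)–(3). ∎

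*Proof of Theorem B.* Let $\mathcal G=\mathcal C$ be the family of spherical sets with at most two elements. Finite subgroups of an amalgam are conjugate into a factor, so every twist is relative to $\mathcal C$. Thus $\Delta=\mathcal T(W,S)$, and $\mathcal V$ is its whole vertex set. This graph is connected and locally finite. The group $O_0$ acts on it with finite stabilisers and finitely many orbits of vertices.

By Theorem D, $O_0$ has a finite-index subgroup $\Gamma$ of type F. It acts freely, and $\Delta/\Gamma$ is a finite graph. Realise the surjection $\pi_1(\Delta/\Gamma)\to\Gamma$ by a cellular map to a finite $K(\Gamma,1)$, and let $M$ be the mapping cylinder.

The finite pair $(M,\Delta/\Gamma)$ is 1-connected. By cell trading [Ge, §4.2], $M$ is homotopy equivalent, relative to $\Delta/\Gamma$, to a finite complex with 1-skeleton $\Delta/\Gamma$. The universal cover of that complex is contractible and has 1-skeleton $\Delta$. ∎

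**Example 8.2 (the linear bound is optimal).** Let $W_0=\langle s_1,s_2,s_3\rangle$ have type $\widetilde A_2$, and let $W=W_0*\langle t\rangle$ with $t^2=1$. For $g\in W_0$ put $S_g=\{s_1,s_2,s_3,gtg^{-1}\}$. These sets are angle-compatible with $S=\{s_1,s_2,s_3,t\}$.

They are pairwise non-conjugate. Indeed, an element of $W$ normalising $\{s_1,s_2,s_3\}$ lies in $W_0$ and preserves the fundamental triangle, so it is trivial.

Up to conjugacy, every twist of $S_g$ yields $S_{w_Lg}$ for some $L\subsetneq\{s_1,s_2,s_3\}$, and $|w_L|\le3$. So passing from $S$ to a conjugate of $S_g$ takes at least $|g|/3$ twists, whereas $\max_{s'\in S_g}|s'|=2|g|+1$.
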